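\documentclass{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Prob}{Conjecture/Problem}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoAA}{Theorem $\mathbf{A'}$}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoBB}{Theorem $\mathbf{B'}$}
\newtheorem*{TheoC}{Theorem C}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Schur multipliers and the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
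We prove that the noncommutative $L_p$-space of a lattice in a higher rank simple Lie group fails the operator space approximation property for $p>2+2/(\h-2)$, where $\h$ is a Coxeter number of the group. This disproves Parcet's conjecture on the critical exponent and rules out the range proposed by de la Salle. The obstruction already applies to Schur multipliers from $S_p$ to $S_\infty$. For those we prove a matching positive result: for every $n\ge3$, the critical exponent of $SL_n(\Z)$ is exactly $2+2/(n-2)$. We also show that local smoothing for Schur multipliers on $S_p$ is equivalent to a matrix-valued Kakeya inequality.
\end{abstract}

\maketitle

\section*{Introduction}

A function $\varphi$ on a locally compact group $\G$ acts on matrices indexed by $\G$ through the Schur multiplier $A\mapsto(\varphi(x^{-1}y)A_{xy})$. Following Lafforgue and de la Salle \cite{LdlS}, $\G$ has $\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}$ if some net in its Fourier algebra tends to $1$ uniformly on compact sets, with uniformly bounded cb-norms on the Schatten class $S_p$. Let $p(\G)$ be the supremum of such $p$. If $\Gamma\subset\G$ is a lattice and $p>p(\G)$, then $L_p(\mathcal L\Gamma)$ fails the operator space approximation property (OAP), so Fourier series on $\Gamma$ with matrix coefficients admit no summation method in $L_p$. Computing $p(\G)$ in higher rank was a main motivation for the H\"ormander-Mikhlin-Schur theorem of Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT}, as explained in \cite{Par,dlS}.

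The first bound was $p(SL_3(\R))\le4$, proved in \cite{LdlS}. Lai and Liu recently showed that equality holds \cite{LL}. De Laat and de la Salle obtained $p(SL_{2d-1}(\R))\le 2d/(d-1)$ in \cite{dLdlS2}. For $Sp_4(\R)$, de Laat's bound $12$ was lowered to $10$ in \cite{dLdlS1}. Two predictions have been put forward.

\begin{Prob}\
\begin{itemize}
\item[i)] \emph{(Parcet \cite[Conjecture 3.5]{Par}, as reported in \cite{LL})} The exponent $p(\G)$ of a simple Lie group is dictated by its real rank. It equals $4$ in rank two.
\item[ii)] \emph{(de la Salle \cite[Question 1.1]{dlS})} Does $L_p(\mathcal LSL_{2d-1}(\Z))$ have the \emph{OAP} for some $p\ne2$? Does it whenever $|\frac1p-\frac12|\le\frac1{2d}$?
\end{itemize}
\end{Prob}

We show that i) is false, and that the second question in ii) has a negative answer for all $d\ge3$. Let $\G$ be a connected simple Lie group. If $\G$ is split or complex, let $\h=\h(\G)$ be the dual Coxeter number of its root system. Otherwise, let $\h$ be the Coxeter number of its restricted Weyl group. In real rank $r$ one always has $\h\ge r+1$. The main values are as follows.
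\[
\begin{array}{l|c}
\G&\h\\ \hline
SL_n(\R),\ SL_n(\C),\ SL_n(\mathbf H)&n\\
Sp_{2r}(\R),\ Sp_{2r}(\C)&r+1\\
SO(r,r),\ SO(r,r+1)&2r-2,\ 2r-1\\
SO(r,m+2),\ SU(r,m),\ Sp(r,m)\quad(m\ge r)&2r\\
\text{split or complex }G_2,F_4,E_6,E_7,E_8&4,\ 9,\ 12,\ 18,\ 30
\end{array}
\]
We shall work with a weaker approximation property. Let $p_*(\G)$ be the supremum of those $p\ge2$ for which some net in $C_0(\G)$ tends to $1$ uniformly on compact sets and gives uniformly bounded Schur multipliers from $S_p$ to $S_\infty$. Clearly $p(\G)\le p_*(\G)$.

\begin{TheoA}
Let $\G$ be a connected simple Lie group of real rank $\ge2$. Then
\[
p(\G)\le p_*(\G)\le 2+\frac2{\h-2}.
\]
In particular, if $\Gamma$ is a lattice in $\G$ and $1<p<\infty$ satisfies $|\frac1p-\frac12|>\frac1{2(\h-1)}$, then $L_p(\mathcal L\Gamma)$ fails the \emph{OAP}.
\end{TheoA}

Thus $SU(2,2)$ and $G_2$ have rank two and exponent at most $3$. Our second result shows that the bound on $p_*$ is exact for special linear groups of every rank.

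\begin{TheoB}
Let $n\ge3$ and $2\le p<2+\frac2{n-2}$. The functions
\[
\varphi_t(g)=\exp\Big(-t\sum_{a,b=1}^n|g_{ab}|\Big),\qquad g\in SL_n(\R),
\]
define Schur multipliers $S_p\to S_\infty$ with norms bounded independently of $t>0$. Consequently, for every lattice $\Gamma\subset SL_n(\R)$,
\[
p_*(\Gamma)=p_*(SL_n(\R))=2+\frac2{n-2}.
\]
\end{TheoB}

The proof of Theorem A follows Lafforgue's scheme \cite{Laf,LdlS}, in which H\"older estimates are added along a path in a Weyl chamber. The new point is the source of those estimates. In place of spheres inside a maximal compact subgroup, we attach to each simple root $\alpha$ a configuration which involves all the roots that can be added to $\alpha$. It matches a bilinear model only up to errors which are small in the uniform norm, and that is enough. The argument treats all simple groups at once and needs no assumption on the center. The bilinear model appears over finite rings in \cite{LdlS}, and Heisenberg subgroups play a related role in Oppenheim's work \cite{Op}. The exponent $2+2/(n-2)$ occurs in \cite{PRS}, for symbols which depend only on a norm of $g$.

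Theorem B rests on a multiplier theorem for symbols which are singular along the curved hypersurface $\langle u,v\rangle=0$. We cut projective space into cells adapted to the input matrix. Away from the singularity, the symbol becomes a product of Mikhlin-type symbols. The remaining blocks are absorbed by a recursion borrowed from range searching \cite{Mat}.

We do not prove that $p(\G)=p_*(\G)$. In particular, we leave open whether $p(SL_n(\R))>2$ for $n\ge4$, and with it the first question in ii) for $d\ge3$. De la Salle showed that a positive answer implies a form of the Kakeya conjecture \cite{dlS}. Theorem C, in the last section, goes in the opposite direction: a Kakeya inequality for matrix-valued functions implies Bochner-Riesz estimates for Schur multipliers, with no loss in dimension or exponent.

\section{Auxiliary results}

\subsection{Schur multipliers}
Given $M:\Omega_1\times\Omega_2\to\C$, let $\|M\|_{p\to q}$ be the supremum of the norms of
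\[
S_p\ni A\longmapsto\big(M(x_i,y_j)A_{ij}\big)\in S_q
\]
over all finite lists $x_i\in\Omega_1$, $y_j\in\Omega_2$, repetitions allowed. For a function $\varphi$ on a group we use the symbol $\varphi(x^{-1}y)$. These norms do not increase under averaging, or under composition with a map in each variable. Moreover
\[
\sup|M|\le\|M\|_{p\to\infty}\le\|M\|_{p\to p}=\|M\|_{p'\to p'}.
\]
For continuous $\varphi$, the number $\|\varphi\|_{p\to p}$ is the cb-norm of the multiplier on $S_p(L_2(\G))$, by \cite[Theorem 1.19]{LdlS}. Duality gives $\|M\|_{p\to\infty}=\|M\|_{1\to p'}$, which can be tested on rank one matrices. Hence
\begin{equation}\label{rankone}
\|M\|_{p\to\infty}=\sup_{\mu,\nu}\big\|\big(\sqrt{\mu_x}\,M(x,y)\sqrt{\nu_y}\big)\big\|_{p'},
\end{equation}
where $\mu,\nu$ run over finitely supported probability measures.

\begin{lemma}\label{lattice}
If $\Gamma$ is a lattice in a connected Lie group $\G$, then $p_*(\Gamma)=p_*(\G)$.
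\end{lemma}

\begin{proof}
Restriction gives $p_*(\Gamma)\ge p_*(\G)$. For the converse we use Haagerup's induction \cite{Ha}. Let $D$ be a Borel fundamental domain of measure $1$, and define $\gamma(g)\in\Gamma$ by $g\in D\gamma(g)$. Given $\varphi\in c_0(\Gamma)$, set
\[
\widetilde\varphi(g)=\int_D\varphi(\gamma(g\omega))\,d\omega=\sum_{\gamma\in\Gamma}\varphi(\gamma)\,|gD\cap D\gamma|.
\]
The functions $|gD\cap D\gamma|$ are coefficients of the regular representation, so they lie in $C_0(\G)$. They add up to $1$, uniformly on compact sets by Dini's theorem. Thus $\widetilde\varphi\in C_0(\G)$, and a bounded net tending to $1$ pointwise induces a net tending to $1$ uniformly on compact sets. The cocycle identity and the invariance of the measure on $\G/\Gamma$ give
\[
\widetilde\varphi(x^{-1}y)=\int_D\varphi\big(\gamma(x^{-1}\omega)\gamma(y^{-1}\omega)^{-1}\big)\,d\omega.
\]
Therefore $\|\widetilde\varphi\|_{p\to\infty}\le\|\varphi\|_{p\to\infty}$.
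\end{proof}

\subsection{A H\"older estimate}
Fix $k\ge1$ and put $Q=[0,1]^k$. Consider the boxes $\Omega_1=[0,1]\times Q$ and $\Omega_2=[-k-3,k+3]\times Q$, and the function
\[
\Phi(x,y)=x_0+y_0+\langle x',y'\rangle,\qquad x=(x_0,x'),\ y=(y_0,y').
\]
For a continuous symbol $M$ on $\Omega_1\times\Omega_2$ and $|s|\le2$, its mean on $\{\Phi=s\}$ is
\[
m(s)=\int_{\Omega_1}\int_QM\big(x,(s-x_0-\langle x',y'\rangle,y')\big)\,dy'\,dx.
\]
We do not assume that $M$ is a function of $\Phi$.

\begin{lemma}\label{holder}
Let $2+\frac2k<p<\infty$ and $0<\theta<\min\{1,\frac k2-\frac{k+1}p\}$. Then
\[
|m(s)-m(0)|\le C_{k,p,\theta}\,|s|^\theta\,\|M\|_{p\to\infty}\qquad\text{for }|s|\le1.
\]
\end{lemma}

\begin{proof}
Given $\phi\in C_c^\infty(-2,2)$, let $T_\phi:L_2(\Omega_2)\to L_2(\Omega_1)$ have kernel $\phi(\Phi(x,y))$. Test the operator with kernel $M\phi(\Phi)$ on constant functions. Approximating both factors uniformly by step functions, we get
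\begin{equation}\label{test}
\Big|\int m\phi\Big|=\Big|\iint M\,\phi(\Phi)\Big|\le|\Omega_2|^{\frac12}\|M\|_{p\to\infty}\|T_\phi\|_p.
\end{equation}
Let $\mathcal H=L_2(Q)$. Given $B:\R\to\mathcal B(\mathcal H)$, define $V_B:L_2(\R;\mathcal H)\to L_2([0,1];\mathcal H)$ by
\[
V_Bf(x_0)=\int_\R e^{2\pi i\xi x_0}B(\xi)f(\xi)\,d\xi.
\]
We have $\|V_B\|_\infty\le\sup\|B(\xi)\|_\infty$ and $\|V_B\|_2^2=\int\|B(\xi)\|_2^2\,d\xi$. By interpolation, $\|V_B\|_p^p\le\int\|B(\xi)\|_p^p\,d\xi$. Up to an isometry, namely a Fourier transform in $y_0$, the operator $T_\phi$ is $V_B$ for $B(\xi)=\widehat\phi(\xi)F_\xi$, where $F_\xi$ has kernel $e^{2\pi i\xi\langle x',y'\rangle}$ on $Q\times Q$. Now $\|F_\xi\|_2=1$, and $\|F_\xi\|_\infty\le\min\{1,|\xi|^{-k/2}\}$ by Plancherel's theorem. So
\[
\|T_\phi\|_p^p\le\int_\R|\widehat\phi(\xi)|^p\min\big\{1,|\xi|^{-\frac{k(p-2)}2}\big\}\,d\xi.
\]
Take $\phi=\zeta_\varepsilon(\cdot-s)-\zeta_\varepsilon$, with $\zeta_\varepsilon$ a smooth positive approximate identity. Then $|\widehat\phi(\xi)|\le2\pi|s\xi|^\theta$. Since $\theta p-k(p-2)/2<-1$, we find $\|T_\phi\|_p\lesssim|s|^\theta$. As $m$ is continuous, we may let $\varepsilon\to0$ in \eqref{test}.
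\end{proof}

\subsection{Counting roots}
Let $\g$ be a real simple Lie algebra of rank $r\ge2$. Fix a Cartan subspace $\fa$, with restricted roots $\Sigma$ and an open Weyl chamber $\fa^+$. Let $\mathfrak n$ be the sum of the positive root spaces. For a simple root $\alpha$ of multiplicity one, set
\[
k(\alpha)=\dim[\g_\alpha,\mathfrak n].
\]
Call a simple subalgebra of $\g$ \emph{full} if it has the same real rank and a Weyl group of the same Coxeter type. After a conjugation it has $\fa$ as a Cartan subspace. Its roots then belong to $\Sigma$ and define the same number of walls, so it has the same chambers as $\g$. We always place full subalgebras in this position.

\begin{lemma}\label{roots}
For every simple root of $\g$, there is a full subalgebra $\g'$ with reduced root system in which the proportional simple root $\alpha$ has multiplicity one and satisfies $k(\alpha)\ge\h(\G)-2$.
\end{lemma}

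\begin{proof}
We first compute $k(\alpha)$ in two situations: when $\g$ is split, and when $\Sigma$ is reduced and $\alpha$ is long of multiplicity one. In both, $\operatorname{ad}\g_\alpha$ maps $\g_\gamma$ isomorphically onto $\g_{\alpha+\gamma}$ whenever $\gamma$ and $\alpha+\gamma$ are roots. In the second situation this holds because the $\alpha$-strings through roots other than $\pm\alpha$ have at most two elements. As $\alpha$ is simple, the involution $\gamma\mapsto-\alpha-\gamma$ of $\{\gamma\in\Sigma:\alpha+\gamma\in\Sigma\}$ exchanges positive and negative roots. Hence
\[
k(\alpha)=\frac12\sum_{\gamma\in\Sigma,\ \alpha+\gamma\in\Sigma}\dim\g_\gamma,
\]
which depends only on the length of $\alpha$. For $A_r,D_r,E_6,E_7,E_8$ it equals $r-1$, $2r-4$, $10$, $16$, $28$. If $m$ is the multiplicity of the short roots, the other values are
\[
\begin{array}{l|cccc}
&B_r&C_r&F_4&G_2\\ \hline
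\alpha\text{ long}&2r-4+m&m(r-1)&4+3m&2\\
\alpha\text{ short},\ m=1&2r-2&2r-2&10&3\\ \hline
\text{dual Coxeter number}&2r-1&r+1&9&4\\
\text{Coxeter number}&2r&2r&12&6
\end{array}
\]
For example, the roots which can be added to $e_1-e_2$ in $B_r$ are the $4(r-2)$ long roots $e_2\pm e_j$, $-e_1\pm e_j$ with $j\ge3$, and the two short roots $e_2,-e_1$. We see that, in a split algebra, $k(\alpha)+2$ is always at least the dual Coxeter number.

By Borel and Tits \cite[Th\'eor\`eme 7.2]{BT}, every $\g$ has a full split subalgebra, whose roots are the $\gamma\in\Sigma$ with $2\gamma\notin\Sigma$. This proves the lemma when $\g$ is split or complex, and also when $\Sigma$ is simply laced, since both Coxeter numbers then agree.

By the classification \cite[Chapter X, Table VI]{He}, the remaining algebras form two lists. The first consists of
\[
\mathfrak{so}(r,l)\ (l\ge r+2),\quad \mathfrak{su}(r,r),\quad \mathfrak{so}^*(4r),\quad \mathfrak e_{7(-25)},\quad \mathfrak e_{6(2)},\quad \mathfrak e_{7(-5)},\quad \mathfrak e_{8(-24)}.
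\]
Here $\Sigma$ is $B_r$, $C_r$ or $F_4$, long roots have multiplicity one, and $m\ge2$. We take $\g'=\g$ for a long root, and the full split subalgebra for a short root. The table shows that $k(\alpha)+2$ is at least the Coxeter number. The second list consists of $\mathfrak{su}(r,l)$ with $l>r$, $\mathfrak{sp}(r,l)$ with $l\ge r$, $\mathfrak{so}^*(4r+2)$ and $\mathfrak e_{6(-14)}$. They have the full subalgebras $\mathfrak{su}(r,r)$, $\mathfrak{su}(r,r)$, $\mathfrak{so}^*(4r)$ and $\mathfrak{so}(2,8)$, which belong to the first list.
\end{proof}

\section{Rigidity beyond the Coxeter exponent}

Equip the Lie algebra $\g$ of $\G$ with a Euclidean norm for which the restricted root space decomposition is orthogonal. Let $\Lip(\varphi)$ be the least $L$ such that
\[
|\varphi(e^Zge^W)-\varphi(g)|\le L(|Z|+|W|)\qquad(g\in\G,\ Z,W\in\g).
\]
For $H\in\fa^+$, let $\ell(H)$ be the minimum of $\gamma(H)$ over the positive roots. We shall prove a quantitative form of Theorem A.

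\begin{TheoAA}
Let $\G$ be as in Theorem A and $2+\frac2{\h-2}<p<\infty$. There are $C,c>0$ such that, whenever $\Lambda=\|\varphi\|_{p\to\infty}+\Lip(\varphi)$ is finite, some $\varphi_\infty\in\C$ satisfies
\[
|\varphi(e^H)-\varphi_\infty|\le C\Lambda e^{-c\ell(H)}\qquad\text{for all }H\in\fa^+.
\]
\end{TheoAA}

\noindent\textbf{1) Reduction to Theorem $\mathbf{A'}$.}
Suppose that $\varphi_i\in C_0(\G)$ tend to $1$ uniformly on compact sets, with $\sup_i\|\varphi_i\|_{p\to\infty}<\infty$. Fix a probability density $f\in C_c^\infty(\G)$ and set
\[
\psi_i(g)=\iint f(a)f(b)\varphi_i(agb)\,da\,db.
\]
The net $(\psi_i)$ has the same properties, and $\Lip(\psi_i)\le C_f\sup|\varphi_i|$ is bounded. Since $\psi_i\in C_0(\G)$, its limit in Theorem $\mathrm A'$ is zero. So $|\psi_i(e^H)|\le C'e^{-c\ell(H)}$ for all $i$, which contradicts $\psi_i(e^H)\to1$ when $\ell(H)$ is large. This gives the bound on $p_*(\G)$. The last assertion of Theorem A follows by duality and two results of \cite{LdlS}: a group has $\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}$ if and only if a given lattice does (Theorem 2.5 there), and the OAP of $L_p(\mathcal L\Gamma)$ implies $\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}$ for $\Gamma$ (Corollary 3.13 there).

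\medskip
\noindent\textbf{2) The bilinear model.}
Fix a simple root of $\g$, and take $\g'$ and $\alpha$ from Lemma \ref{roots}. In steps 2) to 4), all root spaces are those of $\g'$. Put $k=k(\alpha)$, so that $p>2+2/k$. Choose an $\mathfrak{sl}_2$-triple $(H_\alpha,E^+,E^-)$ with $E^\pm\in\g'_{\pm\alpha}$ and $H_\alpha\in\fa$. Decompose
\[
\g'=\fp\oplus\R E^+\oplus\fu,\qquad\fp=\g'_0\oplus\bigoplus_{\gamma>0}\g'_{-\gamma},\qquad\fu=\bigoplus_{\gamma>0,\,\gamma\ne\alpha}\g'_\gamma,
\]
and let $\fu^-\subset\fp$ be the opposite of $\fu$. Let $\lambda$ be the $E^+$-coordinate in this decomposition. It is a nonzero multiple of $\mathrm B(\,\cdot\,,E^-)$, where $\mathrm B$ is the Killing form of $\g'$. The form $\mathrm B$ puts $\fu$ and $\fu^-$ in duality, and $\mathrm B([X,Y],E^-)=\mathrm B(X,[Y,E^-])$. Thus the bilinear form $\lambda([X,Y])$ on $\fu\times\fu^-$ has rank
\[
\dim[E^-,\fu^-]=\dim[E^+,\fu]=k.
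\]
Choose $X_1,\dots,X_k\in\fu$ and $Y_1,\dots,Y_k\in\fu^-$ with $\lambda([X_i,Y_j])=\delta_{ij}$. Given $(x,y)\in\Omega_1\times\Omega_2$, write $X=\sum x'_iX_i$ and $Y=\sum y'_jY_j$.

We claim that, for small $\eta>0$,
\begin{equation}\label{gauss}
e^{\eta^2x_0E^+}e^{\eta X}\,e^{\eta Y}e^{\eta^2y_0E^+}=e^Ze^{uE^+}e^W
\end{equation}
with $Z\in\fp$, $u\in\R$ and $W\in\fu$ which satisfy, uniformly in $(x,y)$,
\begin{equation}\label{model}
|Z|+|W|=O(\eta),\qquad u=\eta^2\Phi(x,y)+O(\eta^3).
\end{equation}
Indeed, the right side of \eqref{gauss} defines coordinates near the identity in the analytic subgroup with Lie algebra $\g'$. Hence $Z,u,W$ are smooth functions of $(\eta,x,y)$. To first order, $Z=\eta Y+O(\eta^2)$, $W=\eta X+O(\eta^2)$ and $u=O(\eta^2)$. The Baker-Campbell-Hausdorff formula now gives
\[
Z+uE^++W+\tfrac{\eta^2}2[Y,X]=\eta(X+Y)+\eta^2(x_0+y_0)E^++\tfrac{\eta^2}2[X,Y]+O(\eta^3).
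\]
Applying $\lambda$ proves \eqref{model}.

\medskip
\noindent\textbf{3) Moving into the chamber.}
Let $H\in\fa^+$ with $\ell=\ell(H)$ large, and set
\[
a=e^{H/2},\qquad\eta=e^{-\ell/16},\qquad R=\eta^{-5/2}.
\]
Consider the group elements
\[
g_x=a\,e^{\eta^2x_0E^+}e^{\eta X},\qquad g'_y=e^{\eta Y}e^{\eta^2y_0E^+}e^{RE^-}a.
\]
The symbol $M(x,y)=\varphi(g_xg'_y)$ is continuous and $\|M\|_{p\to\infty}\le\Lambda$. For $|\tau|\le1$ put $s_\tau=\eta^{1/2}(e^\tau-1)$. We claim that
\begin{equation}\label{level}
M(x,y)=\varphi(e^{H+\tau H_\alpha})+O(\Lambda\eta^{\frac12})\qquad\text{whenever }\Phi(x,y)=s_\tau.
\end{equation}
By \eqref{gauss},
\[
g_xg'_y=a\,e^Z\,e^{uE^+}e^{RE^-}\,e^{W'}a,\qquad W'=e^{-R\operatorname{ad}E^-}W.
\]
The map $\operatorname{ad}E^-$ preserves $\fu$. Its fourth power vanishes there, because root strings have at most four elements. So $W'\in\fu$ and $|W'|\lesssim R^3$. By \eqref{model}, the number $v=1+uR$ equals $e^\tau+O(\eta^{1/2})$, and in particular it is positive. We now use
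\[
e^{uE^+}e^{RE^-}=e^{\frac RvE^-}\,e^{(\log v)H_\alpha}\,e^{\frac uvE^+}.
\]
This is a direct computation in $SL_2(\R)$. It lifts to the universal cover, since $\{(u,R):1+uR>0\}$ is connected and contains the origin. Hence it holds in $\G$. Moving both copies of $a$ to the middle, we obtain
\[
g_xg'_y=e^{\Ad_aZ}\;e^{\frac Rv\Ad_aE^-}\;e^{H+(\log v)H_\alpha}\;e^{\frac uv\Ad_a^{-1}E^+}\;e^{\Ad_a^{-1}W'}.
\]
The map $\Ad_a$ is a contraction on $\fp$. Its norm on the negative root spaces is at most $e^{-\ell/2}=\eta^8$, and so is the norm of $\Ad_a^{-1}$ on the positive ones. Since $R^3\eta^8=\eta^{1/2}$, the four outer exponents are $O(\eta^{1/2})$. Also $\log v=\tau+O(\eta^{1/2})$. The Lipschitz condition gives \eqref{level}.

\medskip
\noindent\textbf{4) One step along a coroot.}
Average \eqref{level} over the level sets $\Phi=s_\tau$ and $\Phi=0$, and apply Lemma \ref{holder} to $M$. For $|\tau|\le1$ this gives
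\begin{equation}\label{step}
|\varphi(e^{H+\tau H_\alpha})-\varphi(e^H)|\le|m(s_\tau)-m(0)|+O(\Lambda\eta^{\frac12})\lesssim\Lambda e^{-\theta\ell(H)/32}.
\end{equation}

\medskip
\noindent\textbf{5) Conclusion.}
The vectors $H_\alpha$, one for each simple root of $\g$, form a basis of $\fa$. If $|H'-H|\le1$, we can pass from $H$ to $H'$ in boundedly many steps of the form \eqref{step}, along which $\ell$ varies by a bounded amount. So, for some $c>0$,
\begin{equation}\label{osc}
|\varphi(e^{H'})-\varphi(e^H)|\lesssim\Lambda e^{-c\ell(H)}.
\end{equation}
For bounded $\ell(H)$ this is trivial, as $|\varphi|\le\Lambda$. Fix a unit vector $H_0\in\fa^+$. Since $\ell(H+jH_0)\ge\ell(H)+j\ell(H_0)$, the sequence $\varphi(e^{H+jH_0})$ converges, and its limit lies within $C\Lambda e^{-c\ell(H)}$ of $\varphi(e^H)$. By \eqref{osc}, the limit does not depend on $H$. This proves Theorems $\mathrm A'$ and A. \qed

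\section{Schur multipliers below the critical exponent}

Multipliers from $S_p$ to $S_\infty$ cannot be composed, while $\varphi_t$ is a product of $n^2$ singular symbols. We therefore prove that multiplication by each factor preserves the whole class.

\begin{TheoBB}
Let $n\ge3$ and $2\le p<2+\frac2{n-2}$. For any sets $\Omega_1,\Omega_2$, any maps $u:\Omega_1\to\R^n$, $v:\Omega_2\to\R^n$ and any symbol $M$,
\[
\big\|e^{-|\langle u(x),v(y)\rangle|}M(x,y)\big\|_{p\to\infty}\le C_{n,p}\|M\|_{p\to\infty}.
\]
\end{TheoBB}

We use two classical results. The first is the boundedness of the triangular truncation on $S_s$ for $1<s<\infty$ \cite{GK}. If $\lambda,c$ are nonnegative functions, each symbol $\chi_{\{\lambda(x)c(y)\le\tau\}}$ is a triangular truncation after reordering. Integrating against $e^{-\tau}d\tau$ gives
\begin{equation}\label{mikhlin}
\big\|e^{-\lambda(x)c(y)}\big\|_{s\to s}\le C_s.
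\end{equation}
The second is the cutting lemma of Chazelle and Friedman \cite{CF}, in the weighted form used in \cite{Mat}. After intersecting its simplices with a cube, it reads as follows.

\smallskip
\noindent\emph{Let $\nu$ be a finitely supported probability measure on the affine hyperplanes of $\R^d$, and let $\rho\ge1$. Any cube in $\R^d$ is covered by at most $C_d\rho^d$ closed convex polytopes, each with nonempty interior and at most $L_d$ vertices, such that the hyperplanes meeting the interior of any one of them have measure at most $1/\rho$.}

\medskip
\noindent\textbf{1) Reductions.}
We may assume that $\Omega_1,\Omega_2$ are finite and $\|M\|_{p\to\infty}=1$. By \eqref{rankone}, the norm to be estimated is continuous in $u$ and $v$. After a perturbation and changes of sign, we may assume that $u(x)=u_1(x)(1,z_x)$ with $u_1(x)>0$ and $z_x\in\R^{n-1}$, and that each set
\[
\Pi_y=\{z\in\R^{n-1}:\langle(1,z),v(y)\rangle=0\}
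\]
is a hyperplane. Let $N=e^{-|\langle u,v\rangle|}M$ and $\Lambda=\|N\|_{p\to\infty}$, which is finite. Put $s=p'$. The hypothesis on $p$ means that
\begin{equation}\label{range}
s\le2\qquad\text{and}\qquad n-1-\frac{ns}2<0.
\end{equation}
Fix probability measures $\mu,\nu$ and let $B=(\sqrt{\mu_x}N(x,y)\sqrt{\nu_y})$. We must bound $\|B\|_s$.

Apply the cutting lemma to the hyperplanes $\Pi_y$, weighted by $\nu$, and to a cube containing every $z_x$. It gives polytopes $\Delta_1,\dots,\Delta_I$ with $I\le C\rho^{n-1}$. Partition $\Omega_1$ into sets $U_i$ such that $z_x\in\Delta_i$ for $x\in U_i$. Let $V_i$ be the set of $y$ for which $\Pi_y$ meets the interior of $\Delta_i$, so that $\nu(V_i)\le1/\rho$. Write
\[
B=\sum_iA_i+\sum_iB_i,
\]
where $A_i$ and $B_i$ are the restrictions of $B$ to $U_i\times(\Omega_2\setminus V_i)$ and $U_i\times V_i$.

\medskip
\noindent\textbf{2) Regular blocks.}
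Let $w_1,\dots,w_L$ be the vertices of $\Delta_i$. For $x\in U_i$ we can write $u(x)=\sum_l\lambda_l(x)(1,w_l)$ with $\lambda_l(x)\ge0$. If $y\notin V_i$, the affine function $\langle(1,z),v(y)\rangle$ does not change sign on $\Delta_i$. Therefore
\[
N(x,y)=M(x,y)\prod_{l=1}^Le^{-\lambda_l(x)c_l(y)},\qquad c_l(y)=|\langle(1,w_l),v(y)\rangle|.
\]
By \eqref{rankone} and \eqref{mikhlin}, $\|A_i\|_s\le C_s^L$. This bound depends only on $n$ and $p$.

\medskip
\noindent\textbf{3) Singular blocks.}
Applying \eqref{rankone} to the normalized restrictions of $\mu$ and $\nu$, we get
\[
\|B_i\|_s\le\Lambda\,\mu(U_i)^{\frac12}\nu(V_i)^{\frac12}.
\]
The matrices $B_i$ occupy disjoint rows, so $B_i^*B_j=0$ for $i\ne j$. Since $s\le2$, the function $T\mapsto\operatorname{tr}T^{s/2}$ is subadditive on positive matrices \cite{McC}. Together with H\"older's inequality, this gives
\[
\Big\|\sum_iB_i\Big\|_s^s\le\sum_i\|B_i\|_s^s\le\Lambda^s\rho^{-\frac s2}I^{1-\frac s2}\le C\Lambda^s\rho^{\,n-1-\frac{ns}2}.
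\]

\medskip
\noindent\textbf{4) Conclusion.}
By \eqref{range}, we can fix $\rho=\rho(n,p)$ so that the last term is at most $(\Lambda/2)^s$. Taking the supremum over $\mu$ and $\nu$ yields $\Lambda\le C_{n,p}+\Lambda/2$. This proves Theorem $\mathrm B'$.

For $x,y\in SL_n(\R)$ we have $t(x^{-1}y)_{ab}=\langle t(x^{-1})^{\mathrm T}e_a,ye_b\rangle$. Starting from $M=1$ and applying Theorem $\mathrm B'$ once for each entry, we obtain $\|\varphi_t\|_{p\to\infty}\le C_{n,p}^{n^2}$. The functions $\varphi_t$ vanish at infinity and tend to $1$ uniformly on compact sets as $t\to0$. Hence $p_*(SL_n(\R))\ge2+2/(n-2)$. Theorem A and Lemma \ref{lattice} complete the proof of Theorem B. \qed

\section{Applications and discussion}

\subsection{The conjectured exponents}
Since $\h\ge r+1$, Theorem A gives the bound $p(\G)\le2r/(r-1)$ for every simple Lie group of real rank $r\ge2$. In most cases it gives more.

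\begin{corollary}\
\begin{itemize}
\item[i)] We have $p(\G)<2r/(r-1)$, unless the restricted root system is $A_r$ or $\G$ is locally isomorphic to $Sp_{2r}(\R)$ or $Sp_{2r}(\C)$. In rank two, all groups outside these exceptions have $p(\G)\le3$. In particular, $p(\G)$ is not a function of the real rank.
\item[ii)] $L_p(\mathcal LSL_{2d-1}(\Z))$ fails the \emph{OAP} when $|\frac1p-\frac12|>\frac1{4d-4}$. For $d\ge3$, this includes exponents with $|\frac1p-\frac12|<\frac1{2d}$.
\end{itemize}
\end{corollary}

\begin{proof}
The exceptions in i) are exactly the groups with $\h=r+1$, and $p(SL_3(\R))=4$ by \cite{LL}. In ii) we have $\h=2d-1$.
\end{proof}

\subsection{Multipliers from $S_p$ to $S_q$}
Interpolating Theorem B with the trivial bound $\|\varphi_t\|_{2\to2}\le1$ gives the following.

\begin{corollary}
If $2\le p\le q\le\infty$ and $\frac12-\frac1p<\frac1{n-1}\big(\frac12-\frac1q\big)$, then the norms $\|\varphi_t\|_{p\to q}$ are bounded independently of $t$.
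\end{corollary}

On $SL_n(\Z)$ the functions $\varphi_t$ are summable, and point masses are contractive multipliers. So the approximations may be taken finitely supported there. By restriction, Theorem B also shows that every connected simple closed subgroup $\G\subset SL_n(\R)$ of real rank $\ge2$ satisfies
\[
2+\frac2{n-2}\le p_*(\G)\le2+\frac2{\h-2}.
\]

\subsection{A matrix Kakeya problem}
Fix $k\ge1$ and $N\ge1$. Let $\mathrm L_p(N)$ be the best constant in the local smoothing inequality
\[
\Big(\int_0^1\big\|\big(e^{iNt\langle x_a,y_b\rangle}A_{ab}\big)\big\|_p^p\,dt\Big)^{\frac1p}\le\mathrm L_p(N)\|A\|_p
\]
for finite lists $x_a,y_b\in Q=[0,1]^k$. Let $\mathrm K_q(N)$ be the best constant in
\[
\Big(\int_0^1\Big\|\sum_vf_v(\cdot-tv)\Big\|_{L_q(\R^k;S_q)}^q\,dt\Big)^{\frac1q}\le\mathrm K_q(N)\Big\|\sum_vf_v\Big\|_{L_q(\R^k;S_q)}.
\]
Here $v$ runs over a finite subset of $[0,N]^k$. The $f_v$ are compactly supported, constant on unit lattice cubes, and take values in positive matrices of any size. For scalar functions this is the dual form of the Nikodym maximal inequality in $\R^{k+1}$.

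\begin{TheoC}
For $1\le q<\infty$,
\[
8^{-k}\,\mathrm L_{2q}(N)^2\le\mathrm K_q(N)\le(8\pi)^k\,\mathrm L_{2q}(N)^2.
\]
\end{TheoC}

\begin{proof}
Let $U_\xi=\operatorname{diag}(e^{i\langle\xi,x_a\rangle})$. Let $c_b$ be the columns of $A$, and let $\rho_v$ be the sum of $c_bc_b^*$ over those $b$ with $Ny_b=v$. The matrix $A_t=(e^{iNt\langle x_a,y_b\rangle}A_{ab})$ satisfies
\[
A_tA_t^*=\sum_vU_{tv}\rho_vU_{tv}^*=:\sigma_t.
\]
Every finite family of positive matrices $\rho_v$ arises in this way. So $\mathrm L_{2q}(N)^2$ is the best constant in
\begin{equation}\label{positive}
\Big(\int_0^1\|\sigma_t\|_q^q\,dt\Big)^{\frac1q}\le C\|\sigma_0\|_q.
\end{equation}

The first inequality of the theorem is a transference argument. Set $G_v(\xi)=U_\xi^*\rho_vU_\xi$ and $f_v(\xi)=\int_{[\xi]+2Q}G_v$, where $[\xi]\in\Z^k$ is the integer part. The diagonal matrix $d=\int_QU_\zeta^*\,d\zeta$ satisfies $\|d^{-1}\|\le2^k$. By the operator Cauchy-Schwarz inequality, $f_v(\xi)\ge\int_{\xi+Q}G_v\ge d\,G_v(\xi)d^*$. Hence, for every $\xi$,
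\[
\Big\|\sum_vf_v(\xi-tv)\Big\|_q\ge4^{-k}\|\sigma_t\|_q,\qquad\Big\|\sum_vf_v(\xi)\Big\|_q\le2^k\|\sigma_0\|_q.
\]
Truncate the $f_v$ to $[-T,T]^k$ and let the integer $T$ tend to infinity. This gives \eqref{positive} with $C=8^k\mathrm K_q(N)$.

For the second inequality we use Berezin quantization. By approximation with step functions, \eqref{positive} holds with $C=\mathrm L_{2q}(N)^2$ for positive trace class operators on $L_2(Q)\otimes\C^l$, where $U_\xi$ is multiplication by $e_\xi(x)=e^{i\langle\xi,x\rangle}$. Let $P_\xi$ be the projection onto $e_\xi$, and set $Jf=\int P_\xi\otimes f(\xi)\,d\xi$. Since $\int P_\xi\,d\xi=(2\pi)^k$, interpolation gives
\[
\|J:L_q(S_q)\to S_q\|\le(2\pi)^{k/q'},\qquad\|J^*:S_q\to L_q(S_q)\|\le(2\pi)^{k/q}.
\]
Take $\rho_v=Jf_v$, so that $\sigma_t=J\sum_vf_v(\cdot-tv)$. The operator $J^*J$ is convolution with $|\langle e_\xi,e_0\rangle|^2$, which is at least $4^{-k}$ on $[-1,1]^k$. As each $f_v$ is constant on unit cubes, $J^*\sigma_t\ge4^{-k}\sum_vf_v(\cdot-tv)$. Combining these bounds with \eqref{positive} completes the proof.
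\end{proof}

The matrix form of the Kakeya maximal conjecture asks whether
\begin{equation}\label{kakeya}
\mathrm K_{1+1/k}(N)\le C_\varepsilon N^\varepsilon\qquad\text{for every }\varepsilon>0.
\end{equation}
Assume \eqref{kakeya}, and let $|\widehat\phi(\xi)|\lesssim(1+|\xi|)^{-1-\delta}$ for some $\delta>0$. Split the Fourier integral of $\phi$ dyadically and apply Theorem C to each piece. This shows that $\phi(\Phi(x,y))$ is a bounded multiplier on $S_p$ for $p=2+2/k$. The Bochner-Riesz symbols $\phi(s)=s_+^\delta e^{-s}$ are included. So, under \eqref{kakeya}, Lemma \ref{holder} would be sharp for multipliers on $S_p$ as well.

A proof of the scalar local smoothing conjecture in every dimension has been announced in \cite{OA}. We do not know whether \eqref{kakeya} holds for $k\ge2$. We conjecture that $p(\G)=p_*(\G)=2+2/(\h-2)$ for every connected simple Lie group of real rank at least two.

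\end{document}
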